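\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Cla}[equation]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\CD}{CD}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\MCP}{MCP}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\title{Topology of Noncollapsed $\CD(K,2)$ Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every noncollapsed $\CD(K,2)$ space is homeomorphic to a surface, whose boundary may be nonempty. Neither infinitesimal Hilbertianity nor any non-branching condition is assumed.
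\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The curvature-dimension condition $\CD(K,N)$ of Sturm and Lott--Villani \cite{S06,LV09} gives a meaning, on a metric measure space, to the bounds ``Ricci curvature at least $K$'' and ``dimension at most $N$''. It holds on Riemannian and Finsler manifolds with the corresponding curvature bounds \cite{O09}, on finite-dimensional normed spaces \cite{V09}, and on their limits. A basic problem in the theory is to determine how much of the local topology of a manifold this condition retains.

\medskip
In the subclass of $\RCD$ spaces \cite{AGS14}, from which Finsler geometries are excluded, a great deal is known. Noncollapsed $\RCD(K,N)$ spaces are manifolds on an open dense set \cite{CC97,DG18,KM21}. Answering a question of Villani, Lytchak and Stadler \cite{LS23} proved that $\RCD(K,2)$ spaces $(X,\dd,\HH^2)$ are Alexandrov spaces, and hence surfaces. For the original $\CD$ condition, the topological question has remained open even in dimension two. To our knowledge, it was not known whether a $\CD(K,2)$ space $(X,\dd,\HH^2)$ has a single manifold point.

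\medskip
We settle the two-dimensional case. Call a $\CD(K,2)$ space $(X,\dd,\mm)$ \emph{noncollapsed} if
\begin{equation}\label{eq:nc}
\theta(x):=\lim_{r\to0}\frac{\mm(B_r(x))}{\pi r^2}<\infty\qquad\text{for every }x\in X.
\end{equation}
This is automatic under the usual noncollapsing assumption $\mm=\HH^2$, see Section~\ref{sec:CD}.

\begin{Thm}[Manifold structure]\label{thm:main}
Every noncollapsed $\CD(K,2)$ space, and in particular every $\CD(K,2)$ space of the form $(X,\dd,\HH^2)$, is homeomorphic to a $2$-manifold with (possibly empty) boundary.
\end{Thm}

No assumption is made on the branching of geodesics, or on the smoothness or strict convexity of the tangent norms.

\medskip
Simple examples show the limits of such a statement. Convex bodies in normed planes satisfy the hypothesis, so boundary does occur and the conclusion cannot be improved to an Alexandrov curvature bound. The analogue in dimension three is false, since the cone over $\mathbb{RP}^2$ is a noncollapsed $\CD(0,3)$ space. Finally, it is not enough to ask that a $\CD(K,N)$ space have Hausdorff dimension two: for large $N$, Magnabosco \cite{M23}, building on \cite{KR15}, found $\CD(0,N)$ subsets of the $\ell^\infty$-plane that have both a one-dimensional and a two-dimensional part.

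\subsection{Topological finiteness}

One step of the proof is quantitative, and this leads to a finiteness theorem. Let $\mathcal M(K,D,v)$ be the class of $\CD(K,2)$ spaces $(X,\dd,\HH^2)$ with $\diam X\le D$ and $\HH^2(X)\ge v>0$.

\begin{Thm}\label{thm:finite}
The class $\mathcal M(K,D,v)$ contains only finitely many homeomorphism types. Moreover, every Gromov--Hausdorff limit of spaces in $\mathcal M(K,D,v)$ is a compact surface with (possibly empty) boundary.
\end{Thm}

\subsection{Structure of CD spaces and related results}

The topological results for $\RCD$ spaces rest on rigidity theorems. In the noncollapsed case, balls of almost maximal volume are almost Euclidean and tangent cones are metric cones, which makes Reifenberg's method available \cite{CC97,KM21,LS23}; see \cite{BPS24} for dimensions three and four. Bru\`e and Deng \cite{BD26} proved that all $\RCD(K,N)$ spaces of essential dimension two are surfaces. They use separation by curves and plane topology in place of Reifenberg's method, as we do. Their separating curves are built from geodesics, by means of the splitting theorem, the non-branching property and semi-local simple connectedness.

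\medskip
These tools are missing in the $\CD$ class. The splitting theorem fails in normed planes, geodesics in the $\ell^\infty$-plane branch everywhere, and the local-to-global property fails in general \cite{R16}, so that one cannot freely pass to covering spaces. The strongest general structure results are measure-theoretic. Magnabosco, Mondino and Rossi \cite{MMR25} proved that noncollapsed spaces with the measure contraction property $\MCP(K,N)$ are rectifiable if their tangents are almost everywhere unique, and Li \cite{L26} recently removed the uniqueness assumption. Li's theorem is an input of our proof. Manifold regularity has been obtained in Finsler-type settings under additional hypotheses of sectional type, such as Busemann convexity \cite{FT26} or concavity \cite{HY26}. Area bounds for balls are studied in \cite{LS26} on spaces that are assumed to be surfaces.

\subsection{Strategy of proof}

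We make no attempt to classify tangent cones at singular points. Instead, we determine the topology of small distance spheres directly. There are four steps.

\begin{itemize}
\item[(i)] \emph{A sharp tube inequality.} We bound the area of a tube around a closed curve in a generic sphere by the value it would have in a normed plane. This is a version of Hotelling's inequality \cite{H39}, and the proof is related to the one by upcrossings in \cite{JS89}. The constant turns out not to depend on the tangent norms. As in \cite{L26}, measure contraction is used to compare derivatives of distance functions with the geometry at small scales.
\smallskip
\item[(ii)] \emph{Closed curves in spheres.} Radial geodesics give a lower bound for the same area, with the same leading term. At the next order, anything attached to the curve must be paid for by a definite drop of the Bishop--Gromov ratio for spheres. The total drop is finite. Hence, around every point, there are arbitrarily small spheres in which each simple closed curve is a whole component.
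\smallskip
\item[(iii)] \emph{Lifting of circle-valued maps.} We rule out small handles by volume comparison on a cyclic cover, in the tradition of \cite{CG71,A90}. The cover is not known to be a $\CD$ space. We get around this with a distance-like function whose thin slabs embed in $X$.
\smallskip
\item[(iv)] \emph{Planarity.} By (ii) and (iii), every point has small neighborhoods bounded by circles or dendrites. We deduce that $H^2_c$ of every connected open set is cyclic. Mac Lane's counting argument \cite{M37} then excludes small Kuratowski graphs, and Claytor's embedding theorem provides the charts.
\end{itemize}

Only step (iii) uses more than $\MCP(K,2)$. We do not know whether Theorem~\ref{thm:main} holds under this weaker condition, and we do not treat measures for which \eqref{eq:nc} fails.

\section{Preliminaries}

A metric measure space $(X,\dd,\mm)$ is complete, separable and not a point, and $\mm$ is a locally finite Borel measure of full support. We write $B_r(p)$, $\overline B_r(p)$ and $S_r(p)$ for open balls, closed balls and spheres. Geodesics are minimizing and have constant speed. For a geodesic $\gamma:[0,1]\to X$ of length $\ell=\ell(\gamma)$, we set $e_\lambda(\gamma):=\gamma_\lambda$.

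\subsection{CD space preliminaries}\label{sec:CD}

We use Sturm's definition of $\CD(K,N)$ \cite{S06}. After lowering $K$ and rescaling, we may take $K=-1$. \emph{From now on, $(X,\dd,\mm)$ is a noncollapsed $\CD(-1,2)$ space.}

The space $X$ is proper and geodesic. By the Bishop--Gromov inequality, $\mm(B_r(x))/V(r)$ is nonincreasing in $r$, where $V(r):=2\pi(\cosh r-1)$. Thus the limit in \eqref{eq:nc} exists, $\mm$ is locally doubling, and there is a universal $c_0>0$ such that
\begin{equation}\label{eq:balls}
\mm(\overline B_r(p))\le 4\theta(p)r^2,\qquad \mm(B_r(x))\ge c_0\,\mm(B_1(p))\,r^2
\end{equation}
whenever $r\le1$ and $x\in B_1(p)$. By the density theorems \cite[2.10.19]{F69}, the measures $\mm$ and $\HH^2$ have the same null sets, and $\HH^2\le C(p)\mm$ on $B_1(p)$.

On any $\CD(-1,2)$ space, $\theta=\sup_r\mm(B_r(\cdot))/V(r)$ is lower semicontinuous. If $\mm=\HH^2$, then $\theta\le1$ almost everywhere \cite[2.10.19]{F69}, hence everywhere. So \eqref{eq:nc} holds in this case.

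\begin{Thm}[Measure contraction \cite{R12}]\label{thm:MCP}
Let $x\in X$ and let $A\subset X$ be a bounded Borel set. There is a measure $\Pi$ on geodesics $\gamma:[0,1]\to X$ starting at $x$ such that $(e_1)_\#\Pi=\mm|_A$ and
\[
(e_\lambda)_\#\Big(\frac{\lambda\sinh(\lambda\ell)}{\sinh\ell}\,\Pi\Big)\le\mm\qquad\text{for all }\lambda\in(0,1].
\]
\end{Thm}

We call $\Pi$ a \emph{contraction of $A$ to $x$}. Note that the weight above is at least $\lambda^2R/\sinh R$ when $\ell\le R$.

For a compactly supported probability measure $\mu=\varrho\mm+\mu^s$, with $\mu^s\perp\mm$, set
\[
\EE(\mu):=\int\sqrt\varrho\,d\mm .
\]
Then $\EE(\mu)^2\le\mm(\supp\mu)$, and $\EE$ is weakly upper semicontinuous on measures supported in a fixed compact set \cite{S06}. The $\CD(-1,2)$ condition gives, for compactly supported probability measures $\mu_i=\varrho_i\mm$, $i=0,1$, a $W_2$-optimal coupling $q$ and a $W_2$-midpoint $\mu$ with
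\begin{equation}\label{eq:CD}
\EE(\mu)\ge\int\tau(\dd(x,y))\big(\varrho_0(x)^{-1/2}+\varrho_1(y)^{-1/2}\big)\,dq(x,y),
\end{equation}
where $\tau(s):=\frac12\cosh(s/2)^{-1/2}$. We also need this for singular measures, in a special case.

\begin{Lem}\label{lem:midpoint}
Let $\mu_0,\mu_1$ be compactly supported probability measures all of whose optimal couplings are concentrated on $\{\dd=s\}$. Then they have a $W_2$-midpoint $\mu$ with $\EE(\mu)\ge\tau(s)(\EE(\mu_0)+\EE(\mu_1))$.
\end{Lem}

\begin{proof}
Keep the absolutely continuous part of $\mu_i$, and approximate its singular part weakly by absolutely continuous measures of the same mass. We obtain $\mu_i^k=\varrho_i^k\mm\rightharpoonup\mu_i$, supported in a fixed compact set $C$, with $\EE(\mu_i^k)\ge\EE(\mu_i)$. Let $q^k$ and $\mu^k$ be given by \eqref{eq:CD}. Along a subsequence they converge to an optimal coupling and to a midpoint $\mu$ of $\mu_0,\mu_1$. In particular $\omega_k:=q^k(\{\dd\ge s+\eps\})\to0$ for each $\eps>0$. We have $\int(\varrho_i^k)^{-1/2}dq^k=\EE(\mu_i^k)$ and $\int(\varrho_i^k)^{-1}dq^k\le\mm(C)$. Since $\tau$ is decreasing, the Cauchy--Schwarz inequality gives
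\[
\EE(\mu^k)\ge\tau(s+\eps)\Big(\EE(\mu_0)+\EE(\mu_1)-2\sqrt{\omega_k\mm(C)}\Big).
\]
Let $k\to\infty$ and then $\eps\to0$.
\end{proof}

\subsection{Slicing by distance spheres}

\begin{Thm}[Rectifiability {\cite[Theorem 1]{L26}}]\label{thm:Li}
An $\MCP(K,2)$ space with $\theta<\infty$ almost everywhere is covered, up to an $\mm$-null set, by countably many Lipschitz images of subsets of $\R^2$.
\end{Thm}

This applies to $X$, since Theorem~\ref{thm:MCP} is the condition $\MCP(-1,2)$. We use it through the following form of the coarea formula.

\begin{Lem}\label{lem:slice}
Fix $p\in X$, and write $f:=\dd(p,\cdot)$ and $S_t:=S_t(p)$. There are a constant $\kappa_0>0$, a Borel function $\kappa:B_1(p)\to[\kappa_0,\infty)$ and a set $\mathcal T\subset(0,1)$ of full measure such that the measures $\nu_t:=\kappa\,\HH^1|_{S_t}$ have the following properties.
\begin{enumerate}
\item $\mm|_{B_1(p)}=\int_0^1\nu_t\,dt$.
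\item For $t\in\mathcal T$, the measure $\nu_t$ is finite and $\delta^{-1}\mm|_{\{t<f<t+\delta\}}\rightharpoonup\nu_t$ as $\delta\downarrow0$.
\item For $t\in\mathcal T$ and $\HH^1$-a.e.\ $y\in S_t$, there is a norm on $\R^2=\{(\alpha,\beta)\}$ with $\|(1,0)\|=1$ and $\|(\alpha,\beta)\|\ge|\beta|$ such that, as $\lambda\downarrow0$,
\[
(X,\lambda^{-1}\dd,\lambda^{-2}\mm,y)\longrightarrow(\R^2,\|\cdot\|,\kappa(y)\,d\alpha\,d\beta,0)
\]
in the pointed measured Gromov--Hausdorff sense, and $\lambda^{-1}(f-t)$ converges locally uniformly to the coordinate $\beta$.
\end{enumerate}
\end{Lem}

\begin{proof}
By Theorem~\ref{thm:Li} and \cite{K94}, almost all of $X$ is a countable disjoint union of sets $\phi(E)$, with $E\subset\R^2$ compact and $\phi$ bi-Lipschitz. Write $\mm|_{\phi(E)}=\phi_\#(\omega\,\mathcal L^2|_E)$, and let $\hat f$ be a Lipschitz extension of $f\circ\phi$ to $\R^2$. At almost every $a\in E$, the map $\phi$ has a metric differential $\|\cdot\|_a$ which is a norm \cite{K94}, and $\hat f$ is differentiable. Also, almost every $a$ is a density point of $E$ and a Lebesgue point of $\omega$, and $y=\phi(a)$ is an $\mm$-density point of $\phi(E)$. By doubling, the last property gives $\dd(z,\phi(E))=o(\dd(z,y))$ as $z\to y$. Hence the rescalings at $y$ converge to $(\R^2,\|\cdot\|_a,\omega(a)\mathcal L^2)$, and those of $f$ converge to $d\hat f_a$.

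The function $f$ is $1$-Lipschitz and decreases at unit rate along a geodesic to $p$, so $d\hat f_a$ has dual norm one. Choose a basis $e,n$ with $\|e\|_a=1$, $d\hat f_a(e)=0$ and $d\hat f_a(n)=1$, and set
\[
\kappa(y):=\omega(a)|\det(e,n)|=\omega(a)\,|e|/|\nabla\hat f(a)|.
\]
In the coordinates $\alpha e+\beta n$, the convergence in (3) holds at $y$.

By Eilenberg's inequality \cite[2.10.25]{F69},
\begin{equation}\label{eq:eil}
\int^*\HH^1(A\cap S_t)\,dt\le\frac4\pi\HH^2(A)\le C(p)\,\mm(A)
\end{equation}
for Borel sets $A\subset B_1(p)$. So an $\mm$-null set meets almost every $S_t$ in an $\HH^1$-null set, and (3) follows. For almost every $t$, the area formula \cite{K94} shows that $\phi$ multiplies Euclidean length on $E\cap\{\hat f=t\}$ by the factor $1/|e|$. The Euclidean coarea formula now gives (1). By (1), the left side of \eqref{eq:eil} equals $\int_A\kappa^{-1}d\mm$. Thus $\kappa\ge\kappa_0$ outside a null set, on which we redefine $\kappa$. Finally, (2) is Lebesgue's differentiation theorem, applied to a countable dense family of test functions.
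\end{proof}

\subsection{Topological preliminaries}\label{sec:top}

A \emph{continuum} is a nonempty compact connected metric space. A continuum of finite $\HH^1$-measure is locally connected \cite{EH43}. A \emph{dendrite} is a locally connected continuum that contains no simple closed curve. Dendrites are contractible and have dimension at most one.

We use \v Cech cohomology $H^*$, and its compactly supported version $H^*_c$, on locally compact metric spaces, with coefficients in $\Z$ or $\Z_2$; see \cite{B97,S66}. For $A$ closed in $Y$ there is a natural exact sequence
\begin{equation}\label{eq:les}
\cdots\to H^k_c(Y\setminus A)\to H^k_c(Y)\to H^k_c(A)\to H^{k+1}_c(Y\setminus A)\to\cdots.
\end{equation}
We also use the Mayer--Vietoris sequence for closed covers, and the \emph{continuity property}: $H^k_c$ of the intersection of a chain of closed sets is the direct limit of their groups $H^k_c$. If $B\subset X$ is open and precompact, every class in $H^1_c(B;\Z)$ is represented by a continuous map $X\to\R/\Z$ that vanishes outside $B$. Its image in $H^1(X;\Z)$ is zero exactly when this map lifts to $\R$.

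It follows from \eqref{eq:les} that $H^1(C)=0$ if $C$ is a closed subset of a dendrite. The same is true of a proper closed subset of a circle, since it lies in an arc.

\begin{Thm}\label{thm:claytor}
Let $Q$ be a locally connected continuum with more than one point, such that $Q\setminus\{x\}$ is connected for every $x\in Q$.
\begin{enumerate}
\item If $Q$ contains no homeomorphic copy of the graphs $K_5$ and $K_{3,3}$, then $Q$ embeds in the sphere $\mathbb S^2$ \cite{C34,T04}.
\item If $Q\subset\mathbb S^2$, then every component of $\mathbb S^2\setminus Q$ is bounded by a simple closed curve \cite[\S61]{K68}.
\end{enumerate}
\end{Thm}

\section{Closed curves in distance spheres}\label{sec:spheres}

This section contains the main geometric step of the paper. We fix $p\in X$ and keep the notation of Lemma~\ref{lem:slice}.

\begin{Thm}\label{thm:spheres}
There are arbitrarily small $t>0$ such that $\HH^1(S_t)<\infty$ and every simple closed curve contained in $S_t$ is a connected component of $S_t$.
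\end{Thm}

For a compact set $\sigma\subset X$ and $R>0$, let
\[
h_R(x):=(R-\dd(x,\sigma))_+ .
\]
The proof compares an upper and a lower bound for $\int h_R\,d\mm$ up to order $R^3$.

\subsection{Tube inequality}

\begin{Pro}\label{pro:tube}
Let $t\in\mathcal T$, let $\sigma\subset S_t$ be a simple closed curve, and let $0<R<\frac12\diam\sigma$. Then
\[
\int h_R\,d\mm\le R\sinh R\;\nu_t(\sigma).
\]
\end{Pro}

We first estimate how fast a ball sweeps out measure when its center moves in $S_t$.

\begin{Lem}[Key lemma]\label{lem:key}
Let $y\in S_t$ be as in Lemma~\ref{lem:slice}(3), and let $c:\R\to S_t$ be $1$-Lipschitz with $c(0)=y$. Suppose that $a(x):=\frac{d}{ds}\big|_{s=0}\dd(x,c(s))$ exists for $\mm$-a.e.\ $x$. Then, for every $R>0$,
\[
\int_{B_R(y)}|a|\,d\mm\le2\kappa(y)R\sinh R .
\]
\end{Lem}

\begin{proof}
Fix $\eps>0$. For $\lambda\in(0,1)$ define
\[
\psi_\lambda(x):=\frac1{\eps\lambda}\max_\pm\big(\dd(x,c(\pm\eps\lambda))-\dd(x,y)\big)_+ .
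\]
Then $0\le\psi_\lambda\le1$, and $\psi_\lambda\to|a|$ almost everywhere as $\lambda\to0$. If $\gamma$ is a geodesic starting at $y$, the triangle inequality gives
\[
\dd(\gamma_1,z)-\dd(\gamma_1,y)\le\dd(\gamma_\lambda,z)-\dd(\gamma_\lambda,y)\qquad\text{for all }z\in X,
\]
so $\psi_\lambda(\gamma_1)\le\psi_\lambda(\gamma_\lambda)$. Integrating against a contraction of $B_R(y)$ to $y$, we get
\begin{equation}\label{eq:key}
\int_{B_R(y)}\psi_\lambda\,d\mm\le\frac{\sinh R}{R}\,\lambda^{-2}\int_{B_{\lambda R}(y)}\psi_\lambda\,d\mm .
\end{equation}

We pass to the limit on the right by Lemma~\ref{lem:slice}(3). Put $e:=(1,0)$. The points $c(\pm\eps\lambda)$ lie in $S_t\cap\overline B_{\eps\lambda}(y)$. Along a subsequence, they therefore converge in the rescaled spaces to points $w_\pm$ of the segment $[-\eps e,\eps e]$. So $\psi_\lambda$ converges locally uniformly to $\eps^{-1}\max_\pm(\|w-w_\pm\|-\|w\|)_+$. By convexity of the norm, this function is at most
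\[
\Psi_\eps(w):=\eps^{-1}\big(\max_\pm\|w\pm\eps e\|-\|w\|\big)\in[0,1].
\]
As $\eps\to0$, we have $\Psi_\eps(w)\to\big|\partial_\alpha\|w\|\big|$ almost everywhere. Letting first $\lambda\to0$ and then $\eps\to0$ in \eqref{eq:key}, we obtain
\[
\int_{B_R(y)}|a|\,d\mm\le\frac{\sinh R}{R}\,\kappa(y)\int_{\{\|w\|\le R\}}\big|\partial_\alpha\|w\|\big|\,d\alpha\,d\beta .
\]
For fixed $\beta$, the function $\alpha\mapsto\|(\alpha,\beta)\|$ is convex and at least $|\beta|$. Its total variation on the interval where it is at most $R$ is thus bounded by $2(R-|\beta|)_+$. Hence the last integral is at most $2R^2$, whatever the norm.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:tube}]
Since $L:=\HH^1(\sigma)<\infty$, the curve has an $L$-periodic arclength parametrization $c:\R\to\sigma$. Fix $x\in X$. The periodic Lipschitz function $s\mapsto(R-\dd(x,c(s)))_+$ has maximum $h_R(x)$. It also vanishes somewhere, because $\diam\sigma>2R$. Its total variation over a period is therefore at least $2h_R(x)$, that is,
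\[
2h_R(x)\le\int_0^L\big|\partial_s\dd(x,c(s))\big|\,\mathbf 1_{B_R(c(s))}(x)\,ds .
\]
By Fubini's theorem, Lemma~\ref{lem:key} applies at $y=c(s)$ for almost every $s$. Integrating in $x$ gives
\[
2\int h_R\,d\mm\le2R\sinh R\int_0^L\kappa(c(s))\,ds=2R\sinh R\;\nu_t(\sigma).\qedhere
\]
\end{proof}

\subsection{Contraction of spheres}

For $t\in\mathcal T$, set
\[
\bar\nu_t:=\frac{\nu_t}{\sinh t},\qquad g(t):=\bar\nu_t(S_t).
\]

\begin{Lem}\label{lem:contract}
Let $s<t$ belong to $\mathcal T$. Let $\varphi,\psi:X\to[0,\infty)$ be continuous, with $\varphi(x)\le\psi(z)$ whenever $\dd(x,z)\le t-s$. Then $\int\varphi\,d\bar\nu_t\le\int\psi\,d\bar\nu_s$.
\end{Lem}

\begin{proof}
Let $\Pi$ be a contraction of $\{t<f<t+\delta\}$ to $p$, and let $\lambda:=s/t$. For $\Pi$-a.e.\ $\gamma$, we have $s<f(\gamma_\lambda)<s+\lambda\delta$. Moreover, $\gamma_\lambda$ is within $\delta$ of the point of $\gamma$ at distance $t-s$ from $\gamma_1$. Thus $\varphi(\gamma_1)\le\psi(\gamma_\lambda)+o(1)$ as $\delta\to0$, uniformly in $\gamma$. By Theorem~\ref{thm:MCP},
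\[
\int_{\{t<f<t+\delta\}}\varphi\,d\mm\le\frac{\sinh t+o(1)}{\lambda\sinh s}\int_{\{s<f<s+\lambda\delta\}}(\psi+o(1))\,d\mm .
\]
Divide by $\delta$ and use Lemma~\ref{lem:slice}(2).
\end{proof}

Taking $\varphi=\psi=1$ shows that $g$ is nonincreasing on $\mathcal T$. We extend it to a nonincreasing function on $(0,1)$. Since
\[
g(t)(\cosh t-1)\le\mm(B_t(p))\le\theta(p)V(t),
\]
we have $0\le g\le2\pi\theta(p)$. By noncollapsing,
\begin{equation}\label{eq:drop}
\int_0^1|g'(t)|\,dt\le2\pi\theta(p)<\infty .
\end{equation}

\begin{Lem}\label{lem:lower}
Let $t\in\mathcal T$ be a point of differentiability of $g$, and let $\sigma\subset S_t$ be nonempty and compact. Then, as $R\to0$,
\[
\int h_R\,d\mm\ge\int h_R^2\,d\nu_t-\tfrac12|g'(t)|\sinh t\;R^3-o(R^3).
\]
\end{Lem}

\begin{proof}
Let $0<a<R$ be such that $t\pm a\in\mathcal T$. Observe that $h_{R-a}(x)\le h_R(z)$ whenever $\dd(x,z)\le a$. Apply Lemma~\ref{lem:contract} to the radii $t-a<t$ with $(\varphi,\psi)=(h_{R-a},h_R)$, and to the radii $t<t+a$ with $(\varphi,\psi)=(R-h_R,R-h_{R-a})$. This gives
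\begin{align*}
\int h_R\,d\bar\nu_{t-a}&\ge\int h_{R-a}\,d\bar\nu_t,\\
\int h_R\,d\bar\nu_{t+a}&\ge\int h_{R-a}\,d\bar\nu_t-R\big(g(t)-g(t+a)\big).
\end{align*}
Multiply these by $\sinh(t-a)$ and $\sinh(t+a)$, whose sum is at least $2\sinh t$. Adding them and integrating in $a$, we find
\[
\int h_R\,d\mm\ge\int\!\!\int_0^R2h_{R-a}\,da\,d\nu_t-R\int_0^R\big(g(t)-g(t+a)\big)\sinh(t+a)\,da .
\]
To conclude, note that $\int_0^R2h_{R-a}\,da=h_R^2$ and $g(t)-g(t+a)=|g'(t)|a+o(a)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:spheres}}

The function $1/\sinh t$ is not integrable near $0$. By \eqref{eq:drop}, there are therefore arbitrarily small $t\in\mathcal T$ at which $g$ is differentiable and
\begin{equation}\label{eq:goodt}
\tfrac12|g'(t)|\sinh t<\tfrac13\kappa_0 .
\end{equation}
Fix such a $t$. Then $\HH^1(S_t)\le\nu_t(S_t)/\kappa_0<\infty$. Let $\sigma\subset S_t$ be a simple closed curve. Since $h_R=R$ on $\sigma$ and $R\sinh R=R^2+O(R^4)$, the leading terms in Proposition~\ref{pro:tube} and Lemma~\ref{lem:lower} cancel. What remains is
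\begin{equation}\label{eq:rest}
\int_{S_t\setminus\sigma}h_R^2\,d\nu_t\le\tfrac12|g'(t)|\sinh t\;R^3+o(R^3).
\end{equation}

Suppose that the component $\Gamma$ of $S_t$ containing $\sigma$ is larger than $\sigma$. For small $R$, the $1$-Lipschitz function $\dd(\cdot,\sigma)$ then takes every value in $(0,R)$ on $\Gamma\setminus\sigma$. Consequently,
\[
\int_{S_t\setminus\sigma}h_R^2\,d\nu_t\ge\kappa_0\int_{\Gamma\setminus\sigma}h_R^2\,d\HH^1\ge\kappa_0\int_0^R(R-s)^2\,ds=\tfrac13\kappa_0R^3 .
\]
As $R\to0$, this contradicts \eqref{eq:goodt} and \eqref{eq:rest}.\qed

\section{Lifting of circle-valued maps}\label{sec:lift}

We next prove that small balls carry no handles, in the following sense.

\begin{Thm}\label{thm:lift}
For every $v>0$ there is $r=r(v)>0$ with the following property. If $\mm(B_1(p))\ge v\,\theta(p)$, then every continuous map $u:X\to\R/\Z$ that vanishes outside $B_r(p)$ lifts to a continuous map $X\to\R$.
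\end{Thm}

Every point $p$ satisfies the hypothesis for some $v>0$. Throughout this section we fix $p$ and $v$, and multiply $\mm$ by a constant so that $\theta(p)=1$.

\subsection{Paths around a point}

\begin{Lem}\label{lem:around}
There is $\eta=\eta(v)\in(0,1/8)$ such that, for $0<\rho\le1/10$, any two points $x,y\in S_\rho(p)$ are joined by a path of length at most $3\rho$ that misses $\overline B_{\eta\rho}(p)$.
\end{Lem}

\begin{proof}
Let $\Pi$ be a contraction of $B_{\rho/2}(y)$ to $x$. Its geodesics have length at most $5\rho/2$, and its mass is at least $c_0v\rho^2/4$ by \eqref{eq:balls}. Let $\mathcal B$ be the set of those geodesics that meet $\overline B_{\eta\rho}(p)$. Each of them lies in $\overline B_{2\eta\rho}(p)$ for a set of parameters $\lambda\in[1/4,1]$ of measure at least $2\eta/5$. For $\lambda\ge1/4$, we have $(e_\lambda)_\#\Pi\le32\,\mm$. Therefore
\[
\tfrac25\eta\,\Pi(\mathcal B)\le32\,\mm(\overline B_{2\eta\rho}(p))\le512\,\eta^2\rho^2 .
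\]
If $\eta$ is small in terms of $v$, some geodesic from $x$ to $B_{\rho/2}(y)$ misses $\overline B_{\eta\rho}(p)$. Follow it, and then follow a geodesic to $y$.
\end{proof}

\begin{Cor}\label{cor:nocut}
If $U\subset X$ is open and connected, then so is $U\setminus\{p\}$.
\end{Cor}

\begin{proof}
We may assume $p\in U$. Join two points of $U\setminus\{p\}$ by a path in $U$. Choose $\rho\le1/10$ so that $B_{3\rho}(p)$ is contained in $U$ and contains neither point. If the path meets $S_\rho(p)$, replace the part between its first and last visits with a path given by Lemma~\ref{lem:around}.
\end{proof}

\subsection{The cyclic cover}

Fix $R=R(v)\in(0,1/4]$ with $4R^2<v$. By \eqref{eq:balls}, $X\ne B_R(p)$, so there is a point $z$ with $\dd(p,z)=R$. Let $0<\rho\le R/100$. For the rest of the section, we assume that some continuous $u:X\to\R/\Z$ vanishes outside $B_{\eta\rho}(p)$ and has no lift. Our goal is to bound $\rho$ from below in terms of $v$.

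Consider the covering space
\[
\widetilde X:=\{(x,a)\in X\times\R: a+\Z=u(x)\},
\]
with projection $\pi(x,a):=x$ and deck transformation $T(x,a):=(x,a+1)$. Let $\tilde\dd$ be the lifted length distance, which is infinite between different components. Each component is a proper geodesic space.

Since $u$ is uniformly continuous, there is $b>0$ such that the coordinate $a$ changes by at most $1$ along any path of length at most $2b$. Hence
\begin{equation}\label{eq:sep}
\tilde\dd\big((x,a),(x',a')\big)\ge2b\,(|a-a'|-1).
\end{equation}
Since $u$ has no lift, it has nonzero degree along some loop based at $z$. So every component of $\widetilde X$ contains a point $(z,-j)$ with $j\ge0$ an integer. Define
\[
F(\xi):=\min_{j\ge0}\Big(\tilde\dd\big(\xi,(z,-j)\big)-bj\Big)+F_0,\qquad\xi\in\widetilde X,
\]
where the constant $F_0$ is chosen below. By \eqref{eq:sep}, the minimum is finite and attained. The function $F$ is $1$-Lipschitz, and shifting the index $j$ shows that
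\begin{equation}\label{eq:shift}
F\circ T\ge F+b .
\end{equation}
Call a unit-speed path in $\widetilde X$ \emph{descending} if $F$ decreases along it at unit rate. A geodesic from $\xi$ to a point $(z,-j)$ that realizes the minimum is descending. Thus every descending path can be prolonged to one that ends at some $(z,-j)$.

Set
\[
\Sigma:=S_\rho(p)\times\{1\},\quad A:=\overline B_{R/4}(z)\times\{1\},\quad
P:=\big(\overline B_{5\rho}(p)\setminus B_\rho(p)\big)\times\{1\}.
\]
The paths of Lemma~\ref{lem:around} stay in the region where $u=0$, so $\Sigma$ has $\tilde\dd$-diameter at most $3\rho$. We choose $F_0$ so that $0\le F\le3\rho$ on $\Sigma$.

\begin{Lem}\label{lem:neck}
We have $R/2\le F\le2R$ on $A$. A descending path starting in $A$ can be prolonged until $F\le-R/2$, and those of its points where $3\rho\le F\le4\rho$ belong to $P$.
\end{Lem}

\begin{proof}
Each $\xi\in A$ is within $5R/4$ of $\Sigma$, so $F(\xi)\le2R$. Prolong a descending path from $\xi$ to some $(z,-j)$. Its second coordinate equals $1$ for as long as its projection stays outside $B_\rho(p)$. Hence the path meets $\Sigma$. Let $\zeta$ be the first point at which it does.

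The part before $\zeta$ has length at least $3R/4-\rho$, so $F(\xi)\ge R/2$. The part after $\zeta$ has length at least $R-\rho$, so $F\le4\rho-R\le-R/2$ at its end. Finally, $0\le F(\zeta)\le3\rho$. A point of the path with $3\rho\le F\le4\rho$ therefore comes no later than $\zeta$ and is within $4\rho$ of it. Such a point lies in $P$.
\end{proof}

\subsection{Concavity along descending paths}

Fix $0<\delta<\min\{b/6,\rho/4\}$. By Lemma~\ref{lem:neck}, there is $s\in[R/2,2R]$ such that the compact set $Z_0:=A\cap\{s\le F\le s+\delta\}$ satisfies
\begin{equation}\label{eq:Z0}
\mm(\pi Z_0)\ge\frac{\delta}{2R}\,\mm(\pi A)\ge\frac{c_0vR}{32}\,\delta .
\end{equation}
Let $\mu_0$ be the probability measure on $Z_0$ that projects to a multiple of $\mm|_{\pi Z_0}$, and let $n:=\lfloor(s+R/2)/\delta\rfloor$. For $1\le i\le n$, let $Z_i$ be the compact set of endpoints of descending paths of length $i\delta$ that start in $Z_0$. Then
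\begin{equation}\label{eq:Zi}
Z_i\subset\{s-i\delta\le F\le s-(i-1)\delta\}.
\end{equation}

Call a sequence of probability measures $\mu_1,\dots,\mu_n$ on $\widetilde X$ \emph{admissible} if, for $0\le i<n$, the measures $\mu_i$ and $\mu_{i+1}$ have a coupling concentrated on the closed set
\[
\{(\xi,\zeta):\tilde\dd(\xi,\zeta)\le\delta,\ F(\zeta)=F(\xi)-\delta\}.
\]
Admissible sequences exist, by Lemma~\ref{lem:neck} and measurable selection. They satisfy $\supp\mu_i\subset Z_i$ and form a weakly compact set. As is customary in branching spaces (cf.\ \cite{R12}), we select good intermediate measures by optimizing. Fix an admissible sequence that maximizes $\sum_iE_i$, where $E_i:=\EE(\pi_\#\mu_i)$.

\begin{Cla}\label{cla:concave}
For $0<i<n$ we have $E_i\ge\dfrac{E_{i-1}+E_{i+1}}{2\cosh\delta}$.
\end{Cla}

\begin{proof}
The measures $\mu_{i\pm1}$ are supported in the slab
\[
\Omega:=\{s-(i+1)\delta\le F\le s-(i-2)\delta\}.
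\]
Let $\xi,\zeta\in\Omega$ satisfy $\dd(\pi\xi,\pi\zeta)\le3\delta$. Any geodesic from $\pi\xi$ to $\pi\zeta$ lifts to a path from $\xi$ to some $T^k\zeta$, and $|F(T^k\zeta)-F(\zeta)|\le6\delta<b$. By \eqref{eq:shift}, $k=0$, so the lift ends at $\zeta$. It follows that $\pi$ is injective on $\Omega$ and that
\[
F(\xi)-F(\zeta)\le\dd(\pi\xi,\pi\zeta)\qquad\text{for all }\xi,\zeta\in\Omega .
\]

By admissibility, $W_2(\pi_\#\mu_{i-1},\pi_\#\mu_{i+1})\le2\delta$. Take any optimal coupling of these two measures on $X$, and lift it to a coupling $q$ of $\mu_{i-1}$ and $\mu_{i+1}$. Then
\[
2\delta=\int\big(F(\xi)-F(\zeta)\big)\,dq\le\int\dd(\pi\xi,\pi\zeta)\,dq\le\Big(\int\dd(\pi\xi,\pi\zeta)^2\,dq\Big)^{1/2}\le2\delta .
\]
Thus $F(\xi)-F(\zeta)=\dd(\pi\xi,\pi\zeta)=2\delta$ for $q$-a.e.\ $(\xi,\zeta)$. Lemma~\ref{lem:midpoint}, applied in $X$, gives a midpoint $\mu$ with $\EE(\mu)\ge\tau(2\delta)(E_{i-1}+E_{i+1})$.

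Like any $W_2$-midpoint, $\mu$ is the law of $\gamma_{1/2}$ for a random geodesic $\gamma$ whose endpoints are optimally coupled. By the above, these geodesics lift to descending paths of length $2\delta$ that carry $\mu_{i-1}$ to $\mu_{i+1}$. If we replace $\mu_i$ by the law of the midpoints of the lifts, the sequence stays admissible. Maximality gives $E_i\ge\EE(\mu)$, and the claim follows because $\tau(2\delta)\ge1/(2\cosh\delta)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lift}}

The numbers
\[
w_i:=E_i-E_0\,\frac{\sinh((n-i)\delta)}{\sinh(n\delta)}
\]
satisfy the inequality of Claim~\ref{cla:concave}, with $w_0=0$ and $w_n\ge0$. At a negative minimum we would have $w_i\ge w_i/\cosh\delta>w_i$. Hence $w_i\ge0$ for all $i$.

Let $I$ be the set of indices $i$ with $[s-i\delta,s-(i-1)\delta]\subset[3\rho,4\rho]$. It has at least $\rho/\delta-2\ge\rho/(2\delta)$ elements. We have $n\delta\le1$, and $(n-i)\delta\ge R/2$ for $i\in I$. Since $E_0^2=\mm(\pi Z_0)$, it follows from \eqref{eq:Z0} that $E_i^2\ge c_1\delta$ for all $i\in I$, where $c_1>0$ depends only on $v$.

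On the other hand, $Z_i\subset P$ for $i\in I$, by Lemma~\ref{lem:neck}. By \eqref{eq:Zi}, no point lies in more than two of the sets $Z_i$, and $\pi$ is injective on $P$. Therefore
\[
\tfrac12c_1\rho\le\sum_{i\in I}E_i^2\le\sum_{i\in I}\mm(\pi Z_i)\le2\,\mm(\overline B_{5\rho}(p))\le200\rho^2 .
\]
So $\rho\ge c_1/400$. The theorem thus holds with $r:=\eta\min\{R/100,\,c_1/800\}$.\qed

\section{Neighborhood bases and cohomology}\label{sec:coh}

We now combine the results of Sections~\ref{sec:spheres} and~\ref{sec:lift}.

\begin{Thm}[Neighborhood basis]\label{thm:basis}
Every $p\in X$ has arbitrarily small connected open neighborhoods $D$ whose topological boundary $\partial D$ is a simple closed curve or a dendrite.
\end{Thm}

\begin{proof}
Let $r$ and $\eta$ be given at $p$ by Theorem~\ref{thm:lift} and Lemma~\ref{lem:around}. Take any $\rho<\min\{r,1/10\}$ with $B_\rho(p)\ne X$, and take $t<\eta\rho$ as in Theorem~\ref{thm:spheres}. Each point of $X\setminus B_\rho(p)$ is joined to $S_\rho(p)$ by a radial geodesic. By Lemma~\ref{lem:around}, all of $X\setminus B_\rho(p)$ therefore lies in one component $W$ of $X\setminus\overline B_t(p)$. Let $\Gamma:=\partial W$, which is a nonempty compact subset of $S_t(p)$. The set $X\setminus W$ is connected, since a geodesic from any of its points to $p$ cannot enter $W$.

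We claim that $\Gamma$ is connected. Suppose that $\Gamma=C_0\sqcup C_1$, with both parts compact and nonempty. Choose a continuous $\varphi:X\to[0,1]$ that equals $1$ on $C_1$ and vanishes on $C_0$ and outside $B_r(p)$. Define $u:=\varphi+\Z$ on $\overline W$ and $u:=0$ on $X\setminus W$. This map is continuous, so it has a lift $\tilde u$ by Theorem~\ref{thm:lift}. By connectedness, $\tilde u$ is constant on $X\setminus W$ and $\tilde u-\varphi$ is constant on $\overline W$. Then $\varphi$ is constant on $\Gamma$, a contradiction.

Thus $\Gamma$ is a continuum of finite length, and so it is locally connected. If it contains a simple closed curve, it equals that curve by the choice of $t$. Otherwise it is a dendrite.

Let $D$ be the component of $X\setminus\Gamma$ that contains $p$. Then $B_t(p)\subset D\subset X\setminus W\subset B_\rho(p)$ and $\partial D\subset\Gamma$. Every point of $S_t(p)$ is a limit of points of $B_t(p)$, so $\partial D=\Gamma$.
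\end{proof}

\subsection{Cohomology in degree two}

In this subsection the coefficients are either $\Z$ or $\Z_2$. The next proof uses the classical device of a minimal closed set carrying a cohomology class.

\begin{Lem}\label{lem:proper}
If $U\subset X$ is open and connected, and $A\subsetneq U$ is closed in $U$, then $H^2_c(A)=0$.
\end{Lem}

\begin{proof}
Suppose that $0\ne\omega\in H^2_c(A)$. By the continuity property and Zorn's lemma, there is a minimal closed set $A_0\subset A$ on which $\omega$ restricts to a nonzero class. It has more than one point.

Since $U$ is connected, $A_0$ has a boundary point $y$ in $U$. Choose $\eps>0$ with $B_{3\eps}(y)\subset U$ and a point $x\in B_\eps(y)\setminus A_0$. Let $p\in A_0$ be a point nearest to $x$. A geodesic from $x$ to $p$ meets $A_0$ only at $p$. Take a neighborhood $D$ of $p$ as in Theorem~\ref{thm:basis}, so small that $\overline D\subset U$, $x\notin\overline D$ and $A_0\not\subset\overline D$. The geodesic crosses $\partial D$, so $A_0\cap\partial D$ is a proper closed subset of $\partial D$. By Section~\ref{sec:top}, $H^1(A_0\cap\partial D)=0$.

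The Mayer--Vietoris sequence now shows that the restriction map
\[
H^2_c(A_0)\to H^2_c(A_0\cap\overline D)\oplus H^2_c(A_0\setminus D)
\]
is injective. Both sets on the right are proper closed subsets of $A_0$. This contradicts minimality.
\end{proof}

\begin{Cor}\label{cor:cyclic}
If $U\subset X$ is open and connected, then $H^2_c(U)$ is a cyclic group, possibly trivial.
\end{Cor}

\begin{proof}
Take $D$ as in Theorem~\ref{thm:basis} with $\overline D\subsetneq U$. By Lemma~\ref{lem:proper}, $H^2(\overline D)=0$ and $H^2_c(U\setminus D)=0$. By \eqref{eq:les}, both maps $H^1(\partial D)\to H^2_c(D)\to H^2_c(U)$ are onto. The first group is cyclic.
\end{proof}

\subsection{Cohomology in degree one}

Theorem~\ref{thm:lift} concerns integral classes, so it does not detect a small M\"obius band. Corollary~\ref{cor:cyclic} lets us pass to $\Z_2$ coefficients.

\begin{Lem}\label{lem:mod2}
Let $p$ and $r$ be as in Theorem~\ref{thm:lift}.
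\begin{enumerate}
\item The image of $H^1_c(B_r(p);\Z_2)\to H^1(X;\Z_2)$ has dimension at most one.
\item There is an open ball $B$ centered at $p$ such that the map $H^1_c(B;\Z_2)\to H^1(B;\Z_2)$ is zero.
\end{enumerate}
\end{Lem}

\begin{proof}
Consider the Bockstein sequence
\[
H^1_c(B_r(p);\Z)\to H^1_c(B_r(p);\Z_2)\to H^2_c(B_r(p);\Z)\xrightarrow{\ 2\ }H^2_c(B_r(p);\Z).
\]
A cyclic group has at most one element of order two. So the reductions of integral classes form a subgroup of index at most two in $H^1_c(B_r(p);\Z_2)$. By Theorem~\ref{thm:lift}, this subgroup maps to zero in $H^1(X;\Z_2)$. This proves (1).

Every \v Cech class of positive degree vanishes on some neighborhood of $p$. Choose $B\subset B_r(p)$ on which a generator of the image in (1) vanishes. The map in (2) factors through that image, so it is zero.
\end{proof}

\section{Manifold structure}

In this last section, all coefficients are in $\Z_2$. We first prove local planarity, and then deduce the theorems of the introduction.

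\begin{Pro}\label{pro:planar}
A ball $B$ as in Lemma~\ref{lem:mod2}(2) contains no homeomorphic copy of $K_5$ or $K_{3,3}$.
\end{Pro}

\subsection{Proof of Proposition~\ref{pro:planar}}

Suppose that $G\subset B$ is such a copy. The map $H^1_c(B)\to H^1(G)$ is zero. By \eqref{eq:les}, the connecting map
\[
\partial^*:H^1(G)\to H^2_c(B\setminus G)=\bigoplus_OH^2_c(O)
\]
is injective, where $O$ runs over the components of $B\setminus G$. By Corollary~\ref{cor:cyclic}, each summand is $0$ or $\Z_2$. Call $O$ a \emph{face} in the second case. The $O$-coordinate of $\partial^*$ is then a linear form on $H^1(G)$, that is, an element $z_O$ of the cycle space $H_1(G)$. Since $\partial^*$ is injective, the cycles $z_O$ span $H_1(G)$.

\begin{Cla}
Each edge of $G$ occurs in $z_O$ for at most two faces $O$.
\end{Cla}

\begin{proof}
Let $e$ be an open edge, and let $U$ be the component of the open set $B\setminus(G\setminus e)$ that contains $e$. Then $e$ is closed in $U$, and $U\setminus e$ is a union of components of $B\setminus G$. In the exact sequence
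\[
H^1_c(e)\to H^2_c(U\setminus e)\to H^2_c(U),
\]
the outer terms have dimension at most one. Hence $U$ contains at most two faces.

The coefficient of $e$ in $z_O$ is the $O$-coordinate of $\partial^*e^*$, where $e^*\in H^1(G)$ is the image of the generator of $H^1_c(e)$. By naturality, $\partial^*e^*$ is the image of that generator under the first map above. It therefore belongs to the summand $H^2_c(U\setminus e)$, and the coefficient vanishes unless $O\subset U$.
\end{proof}

We finish with the count from \cite{M37}. Choose a basis $z_1,\dots,z_k$ of $H_1(G)$ among the $z_O$, and set $z_0:=z_1+\dots+z_k$. The cycles $z_0,\dots,z_k$ are nonzero, and each edge occurs in either none or exactly two of them. For $K_5$, we have $k=6$, there are $10$ edges, and a nonzero cycle has at least $3$ edges. This gives $7\cdot3\le20$. For $K_{3,3}$, we have $k=4$, there are $9$ edges, and a nonzero cycle has at least $4$ edges. This gives $5\cdot4\le18$. Both inequalities are false.\qed

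\subsection{Proof of Theorem~\ref{thm:main}}

Fix $p\in X$ and a ball $B$ as in Lemma~\ref{lem:mod2}(2). By Theorem~\ref{thm:basis}, $p$ has a connected open neighborhood $D$ such that $Q:=\overline D\subsetneq B$ and $\Gamma:=\partial D$ is a simple closed curve or a dendrite.

The continuum $Q$ is locally connected. This is clear at points of $D$. If $x\in\Gamma$ and $y\in Q$ is close to $x$, follow a geodesic from $y$ towards $x$ until it first meets $\Gamma$. This segment lies in $Q$, and its endpoint is joined to $x$ by a small connected subset of $\Gamma$.

For every $x\in Q$, the set $D\setminus\{x\}$ is connected by Corollary~\ref{cor:nocut}, and it is dense in $Q\setminus\{x\}$. So $Q\setminus\{x\}$ is connected. By Proposition~\ref{pro:planar} and Theorem~\ref{thm:claytor}, we may regard $Q$ as a subset of $\mathbb S^2$ whose complementary components are Jordan domains. By Lemma~\ref{lem:proper}, $H^2(Q)=0$, so $Q\ne\mathbb S^2$.

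In the exact sequence $H^1_c(D)\to H^1(Q)\to H^1(\Gamma)$, the first map factors through $H^1_c(B)\to H^1(B)$ and is therefore zero. By Alexander duality, the number of components of $\mathbb S^2\setminus Q$ is
\[
1+\dim H^1(Q)\le1+\dim H^1(\Gamma).
\]

\noindent\textbf{Case 1:} $\Gamma$ is a dendrite. Then $Q$ is the complement of one Jordan domain. By the Schoenflies theorem it is a closed disk, and $D$ is an open subset of it.

\smallskip
\noindent\textbf{Case 2:} $\Gamma$ is a simple closed curve. Since $D$ is connected, it misses one of the two components $\Delta$ of $\mathbb S^2\setminus\Gamma$. Thus $\mathbb S^2\setminus Q=\Delta\sqcup\Delta'$, where $\Delta'$ is empty or a Jordan domain. Hence $D=(\mathbb S^2\setminus\Delta')\setminus\overline\Delta$ is an open subset of the sphere or of a closed disk.

\smallskip
In both cases $p$ has a neighborhood homeomorphic to an open subset of the closed half-plane.\qed

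\subsection{Proof of Theorem~\ref{thm:finite}}

We may again assume $K=-1$, after changing $D$ and $v$. Let $X\in\mathcal M(-1,D,v)$. By Theorem~\ref{thm:main}, it is a compact surface, and we now write $\partial X$ for its manifold boundary. We have $\theta\le1$, and the Bishop--Gromov inequality bounds $\HH^2(B_1(p))$ from below in terms of $D$ and $v$. So Theorem~\ref{thm:lift} holds at every point with the same radius $r=r(D,v)$. Cover $X$ by $n\le n(D,v)$ balls $B_{r/10}(x_i)$, and set $B_i:=B_r(x_i)$. By Lemma~\ref{lem:mod2}(1) and Lefschetz duality, each map
\begin{equation}\label{eq:rankone}
H_1(B_i,B_i\cap\partial X)\to H_1(X,\partial X)
\end{equation}
has rank at most one.

If $B_i$ met three components of $\partial X$, then paths in $B_i$ from the first to the other two would give independent classes in $H_1(X,\partial X)$. Hence $\partial X$ has at most $2n$ components.

Join $x_i$ to $x_j$ by a geodesic whenever $\dd(x_i,x_j)\le3r/10$. After subdivision into arcs of diameter less than $r/10$, any loop in $X$ is homologous to a cycle made of these geodesics plus a sum of loops, each contained in some $B_i$. By \eqref{eq:rankone}, the map $H_1(X)\to H_1(X,\partial X)$ has rank at most $n^2+n$. This rank is twice the genus if $X$ is orientable, and the number of cross-caps otherwise. The first assertion now follows from the classification of compact surfaces.

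Finally, let $X_k\in\mathcal M(-1,D,v)$ converge to a compact space $Y$. The probability measures $\HH^2/\HH^2(X_k)$ are uniformly doubling, so a subsequence converges to a measure $\mm_Y$ with full support. By stability \cite{S06}, $(Y,\dd_Y,\mm_Y)$ satisfies $\CD(-1,2)$. Moreover, $\mm_Y(B_s(y))\le V(s)/v$ for all $y$ and $s$. Thus $Y$ is not a point and is noncollapsed, and Theorem~\ref{thm:main} applies.\qed

\end{document}
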